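\documentclass[reqno]{amsart}
\usepackage{times,amssymb,amsmath,amsthm}
\usepackage[mathscr]{eucal}
\usepackage{hyperref}
\usepackage[margin=1.4in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}[section]

\newcommand{\cB}{\mathscr B}
\newcommand{\cC}{\mathscr C}
\newcommand{\cF}{\mathscr F}
\newcommand{\cN}{\mathscr N}
\newcommand{\cP}{\mathscr P}
\newcommand{\cU}{\mathscr U}
\newcommand{\cV}{\mathscr V}
\newcommand{\CC}{\mathbb C}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{High-rate storage codes on expanders over division algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A storage code on a graph places a symbol on every vertex in such a way that each symbol is determined by the symbols on the neighboring vertices. Triangle-free graphs with codes of rate close to 1 are known, but they are designed together with their codes.

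We show that once the coefficients may lie in a division algebra of characteristic zero, \emph{every} $d$-regular graph with $N$ vertices and second absolute eigenvalue $\lambda$ carries a linear storage code of rate at least $1-2\lambda/d-2/N$. This is a case of a general theorem on low-rank matrix completion. It follows that Shannon inequalities, the copy lemma and common information cannot prove a smaller upper bound on the storage capacity of any such graph over finite alphabets. It also follows that every complex matrix becomes non-rigid over some division algebra.

Applying the theorem to a Ramanujan graph and to its complement, we obtain two division algebras whose tensor product is not stably finite. Neither of them is linear sofic, that is, approximable by matrices in the rank metric.
\end{abstract}
\maketitle

\section{Introduction}

Let $G(V,E)$ be a graph on $N$ vertices, and write $\cN(v)$ for the set of neighbors of $v$. A set $\cC$ of words indexed by $V$ is a \emph{storage code} on $G$ if any two codewords that agree on $\cN(v)$ also agree at $v$, for every vertex $v$. The notion comes from distributed storage \cite{Maz}, and it is closely tied to index coding and to guessing games. In this paper the alphabet is a division ring $D$, the code is a right subspace of $D^N$, and its \emph{rate} is $\dim_D\cC/N$. For a finite field this is the usual linear storage code.

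A perfect matching gives rate $1/2$, and large cliques give rate close to $1$. Barg and Z\'emor \cite{BZ} asked how high the rate can be when there are no triangles, and constructed coset graphs with rate tending to $3/4$. Rates tending to 1 are attained in \cite{BSY,HX,DHWX,Zab}, and also follow from earlier work on minrank \cite{CPR,GH}. All these graphs are special. For a graph that is handed to us, such as a random regular graph or a Ramanujan graph, the problem over large alphabets is open from both sides. On expanders, the edge-vertex codes studied in \cite[Sec.~6]{BZ} have rate at most $1/2$, while the independence bound leaves room for rate close to $1$.

Our main result says that over division algebras expansion alone is enough. Let $G$ be $d$-regular, and let $\lambda$ be the largest absolute value of an eigenvalue of its adjacency matrix on the space orthogonal to the all-one vector. We prove that $G$ has a storage code of rate at least $1-2\lambda/d-2/N$ over a division algebra of characteristic zero (Theorem~\ref{thm:storage}).

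\begin{example}\label{ex:LPS}
Let $p,q\equiv1\pmod4$ be distinct primes, where $p$ is a square modulo $q$ and $q$ is large compared to $p$. The graph $X^{p,q}$ of Lubotzky, Phillips and Sarnak \cite{LPS} has degree $p+1$, satisfies $\lambda\le2\sqrt p$, and has girth at least $2\log_pq$. Although it looks like a tree around every vertex, it carries a code of rate at least $1-4/\sqrt p-2/N$.
\end{example}

Our alphabets are infinite, and we do not obtain codes over finite fields. Dimension over a division ring does, however, obey the rules on which the standard converse bounds rest. The theorem therefore shows that these methods cannot bound the capacity of good expanders away from $1$. It also shows that they cannot prove a lower bound larger than $O(\sqrt N)$ for index coding on a random graph (Corollary~\ref{cor:LP}).

The codes come from a theorem on completing partial matrices (Theorem~\ref{thm:complete}), which has two consequences in ring theory. For every field $F$ of characteristic zero we find division algebras $D_1,D_2$ such that:
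\begin{enumerate}
\item[(A)] the ring $D_1\otimes_FD_2$ is not stably finite, and in fact some free module of finite rank over it maps onto a free module of larger rank (Theorem~\ref{thm:tensor});
\item[(B)] neither $D_1$ nor $D_2$ is linear sofic over any field of characteristic zero (Theorem~\ref{thm:sofic}).
\end{enumerate}
To our knowledge it was open whether division algebras with either property exist; see \cite{CohnSF,AP,Jai} for background. The closest result we know is due to K\"uhne, Pendavingh and Yashfe \cite{KPY}, who found a matroid representable over a division ring that is not multilinear. Their example rests on the Weyl algebra, which has no finite-dimensional representations but does have approximate ones. The obstruction in (B) survives approximation.

The proof brings together known tools. We borrow stresses from the theory of matrix completion \cite{SC}, the scaling of subspaces from Barthe and Forster \cite{Bar,For,BCCT}, a fourth-moment estimate from rank bounds for design matrices \cite{BDWY,DGOS}, and an embedding theorem from Cohn \cite{CohnFIR}. The new step is to use analytic \emph{lower} bounds on the rank of complex matrices to \emph{construct} matrices of low rank over a division algebra.

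Section~\ref{sec:background} collects background. Section~\ref{sec:free} introduces two auxiliary codes built on a free group, and Section~\ref{sec:necessary} derives necessary conditions on the supports of words in their product. Section~\ref{sec:main} proves the completion theorem and constructs the storage codes. Section~\ref{sec:tensor} proves (A) and (B), and Section~\ref{sec:discussion} lists some open problems.

\section{Background}\label{sec:background}

\subsection{Storage codes, index codes, and matrix completion}\label{sec:completion}
The rank of a matrix $M$ over a division ring is the least $m$ for which $M=PQ$, where $P$ has $m$ columns and $Q$ has $m$ rows. It is subadditive, it does not increase under multiplication, and it does not change when the division ring is enlarged.

We say that $M$ \emph{fits} $G$ if $M_{vv}=1$ for all $v$ and $M_{uv}=0$ for all distinct nonadjacent $u,v$. Suppose that $M=PQ$ fits $G$ and has rank $m$. Every $c\in D^N$ satisfies
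\[
c_v=(PQc)_v-\sum_{u\in\cN(v)}M_{vu}c_u .
\]
Hence $\{c:Qc=0\}$ is a storage code of dimension at least $N-m$, and $c\mapsto Qc$ is an index code of length $m$ with side information graph $G$. To build a code, then, we have to complete a partial matrix whose entries on the diagonal and on the nonedges are prescribed.

\subsection{Bounds for storage codes}\label{sec:bounds}
The standard upper bound on the rate is the linear program of Blasiak, Kleinberg and Lubetzky \cite{BKL}, stated for storage codes in \cite{MMV}. It maximizes $z(V)$ over polymatroids $z$ such that
\begin{equation}\label{eq:LP}
z(\{v\})\le1,\qquad z(\cN(v)\cup\{v\})=z(\cN(v))\qquad(v\in V).
\end{equation}
The program can be strengthened by requiring that $z$ extend to a larger ground set through a sequence of steps of two kinds. Let $\Omega$ be the current ground set and let $S,T\subset\Omega$.
\begin{itemize}
\item A \emph{copy step} adjoins a copy $T'$ of $T\setminus S$, such that $z$ has the same values on subsets of $S\cup T'$ as on the corresponding subsets of $S\cup T$, and $z(\Omega\cup T')+z(S)=z(\Omega)+z(S\cup T')$.
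\item A \emph{common information step} adjoins an element $w$ such that $z(S\cup\{w\})=z(S)$, $z(T\cup\{w\})=z(T)$ and $z(\{w\})=z(S)+z(T)-z(S\cup T)$.
\end{itemize}
Copy steps are valid for all codes and yield non-Shannon inequalities such as that of Zhang and Yeung \cite{ZY}; they are known to improve bounds for index coding \cite{SJ}. Common information steps are valid for linear codes and yield the Ingleton inequality and its relatives \cite{DFZ}.

\begin{lemma}\label{lem:LP}
Let $\cC$ be a storage code on $G$ over a division ring. There is a polymatroid that satisfies \eqref{eq:LP}, has $z(V)=\dim\cC$, and admits every finite sequence of copy steps and common information steps.
\end{lemma}
\begin{proof}
In the dual space $H$ of $\cC$, let $H_v$ be spanned by the functional $c\mapsto c_v$. Put $H_S=\sum_{v\in S}H_v$ and $z(S)=\dim H_S$. This polymatroid satisfies \eqref{eq:LP}, and $z(V)=\dim\cC$. Both steps can be carried out within the class of subspace arrangements. For a copy step, glue two copies of $H$ along $H_S$ and take the subspaces of $T'$ in the second copy. For a common information step, set $H_w=H_S\cap H_T$.
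\end{proof}

\subsection{Division algebras}
A division algebra over $F$ is a division ring whose center contains $F$. We use two classical constructions.

\begin{theorem}[Mal'cev, Neumann \cite{Neu}]\label{thm:MN}
A free group $\Gamma$ has a total order invariant under left and right multiplication. For any field $F$, the formal sums $\sum_{g\in\Gamma}a(g)g$ with $a(g)\in F$ and well-ordered support form a division algebra $F((\Gamma))$ over $F$.
\end{theorem}

\begin{theorem}[Cohn {\cite[Secs.~2.4--2.6 and 7.5]{CohnFIR}}]\label{thm:Cohn}
Let $L$ be a division ring and let $\cB$ be an $L$-bimodule. The tensor ring
$L\oplus\cB\oplus(\cB\otimes_L\cB)\oplus\cdots$
embeds in a division ring.
\end{theorem}
In Cohn's terms, the tensor ring satisfies the weak algorithm, so it is a free ideal ring and has a universal field of fractions.

\section{Codes on a free group and the scaling connection}\label{sec:free}

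\subsubsection*{Notation}
Fix positive integers $n$ and $r$, and write $[n]=\{1,\dots,n\}$. Let $\Gamma$ be the free group on generators $x_{ui}$, where $u\in[n]$ and $i\in[r]$, and let $L=F((\Gamma))$. Consider two codes of length $n$ over $L$, each with $r$ parity checks:
\begin{align*}
\cU&=\Big\{a\in L^n:\ \sum_{u}a_ux_{ui}=0\text{ for all }i\in[r]\Big\},\\
\cV&=\Big\{b\in L^n:\ \sum_{v}x_{vi}b_v=0\text{ for all }i\in[r]\Big\}.
\end{align*}
We regard them as vector spaces over $F$. For an $F$-subspace $U\subset L^n$, let $U_u\subset L$ be its projection on coordinate $u$. In this section and the next, all dimensions are over $F$.

When $\dim U=1$, the next lemma says that a nonzero codeword has weight greater than $r$. Its point is that the same bound holds for subspaces of every finite dimension. This is a linear form of the non-amenability of free groups; compare \cite{Elek}.

\begin{lemma}\label{lem:spread}
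If $U$ is a nonzero finite-dimensional $F$-subspace of $\cU$ or of $\cV$, then
\begin{equation}\label{eq:spread}
\sum_{u=1}^n\dim U_u>r\dim U .
\end{equation}
\end{lemma}
\begin{proof}
We treat $U\subset\cU$; for $\cV$, reverse the order of all products. For $a\in L\setminus\{0\}$ let $\nu(a)$ be the least element of its support, so that $\nu(ag)=\nu(a)g$ for $g\in\Gamma$. For a finite-dimensional subspace $W\subset L$, put $\nu(W)=\{\nu(a):0\ne a\in W\}$. Gaussian elimination gives $|\nu(W)|=\dim W$.

Let $k=\sum_u\dim U_u$ and $W_i=\sum_uU_ux_{ui}$. The map $a\mapsto\sum_ua_ux_{ui}$ sends $\bigoplus_uU_u$ onto $W_i$, and its kernel contains $U$. Therefore
\begin{equation}\label{eq:Wi}
\dim W_i\le k-\dim U .
\end{equation}

Form a bipartite graph with left vertices $(u,g)$, $g\in\nu(U_u)$, and right vertices $(i,h)$, $h\in\nu(W_i)$. Join each left vertex $(u,g)$ to $(i,gx_{ui})$ for every $i\in[r]$. The graph has $rk$ edges. Suppose that it has a cycle
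$(u_1,g_1),(i_1,h_1),\dots,(u_\ell,g_\ell),(i_\ell,h_\ell)$.
Distinct neighbors of a vertex have distinct first coordinates, so $u_j\ne u_{j+1}$ and $i_j\ne i_{j+1}$, with indices modulo $\ell$. Following the cycle, we find
\[
x_{u_1i_1}x_{u_2i_1}^{-1}\,x_{u_2i_2}x_{u_3i_2}^{-1}\cdots x_{u_\ell i_\ell}x_{u_1i_\ell}^{-1}=1 .
\]
The word on the left is reduced and nonempty, which is impossible. So the graph is a nonempty forest, and it has fewer edges than vertices. By \eqref{eq:Wi}, this gives $rk<k+r(k-\dim U)$, which is \eqref{eq:spread}.
\end{proof}

Over $\CC$, the inequality \eqref{eq:spread} can be converted into a statement about norms. The next lemma is a one-sided version of the scaling theorems in \cite{Bar,For,BCCT}, and we include a proof.

\begin{lemma}\label{lem:scale}
Let $F=\CC$, and let $U$ be a nonzero finite-dimensional subspace of $\cU$ or of $\cV$. There are Hermitian norms on $U_1,\dots,U_n$ such that
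\begin{equation}\label{eq:flat}
\|a_u\|^2\le\frac1r\sum_{w=1}^n\|a_w\|^2\qquad\text{for all }a\in U,\ u\in[n].
\end{equation}
\end{lemma}
\begin{proof}
Ignore the coordinates with $U_u=0$. Choose bases, so that $U=\CC^\rho$ and the projection $U\to U_u$ is given by a matrix $H_u$ of full row rank. On the Hermitian matrices $Z\succeq I$, consider the function
\[
f(Z)=\sum_u\log\det(H_uZH_u^*)-r\log\det Z .
\]

We first show that $f$ attains its minimum. Write $Z=O\diag(e^{t_1},\dots,e^{t_\rho})O^*$, where $O$ is unitary and $t_1\ge\dots\ge t_\rho\ge t_{\rho+1}:=0$. For any set $J$ of $\dim U_u$ column indices, the Cauchy--Binet formula gives
\begin{equation}\label{eq:CB}
\det(H_uZH_u^*)\ge|\det(H_uO)_J|^2\exp\Big(\sum_{j\in J}t_j\Big).
\end{equation}
Fix a unitary matrix $O_0$, and let $J_u$ be the set of pivot columns of $H_uO_0$. Then $|J_u\cap[j]|$ is the dimension of the image under $H_u$ of the span of the first $j$ columns of $O_0$. Lemma~\ref{lem:spread}, applied to this span, yields $\sum_u|J_u\cap[j]|\ge rj+1$. Summing by parts, we obtain
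\[
\sum_u\sum_{j\in J_u}t_j-r\sum_{j=1}^\rho t_j
=\sum_{j=1}^\rho(t_j-t_{j+1})\Big(\sum_u|J_u\cap[j]|-rj\Big)\ge t_1 .
\]
The minors $\det(H_uO)_{J_u}$ are bounded away from zero for $O$ in a neighborhood of $O_0$, and finitely many such neighborhoods cover the unitary group. Thus \eqref{eq:CB} implies $f(Z)\ge t_1-\kappa$ for a constant $\kappa$ independent of $Z$. The sublevel sets of $f$ are therefore compact, and a minimizer $Z$ exists.

Define the norm on $U_u$ by $\|y\|^2=y^*(H_uZH_u^*)^{-1}y$. For $a\in\CC^\rho$ and $\epsilon\ge0$ we have $Z+\epsilon aa^*\succeq I$. So the derivative of $f(Z+\epsilon aa^*)$ at $\epsilon=0$ is nonnegative, which means that
\[
\sum_w\|H_wa\|^2\ge r\,a^*Z^{-1}a .
\]
On the other hand, $Z^{1/2}H_u^*(H_uZH_u^*)^{-1}H_uZ^{1/2}$ is an orthogonal projection, so $\|H_ua\|^2\le a^*Z^{-1}a$. The last two inequalities give \eqref{eq:flat}.
\end{proof}

\section{Necessary conditions for supports in the product code}\label{sec:necessary}

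We keep the notation of Section~\ref{sec:free}. An element $c$ of the product code $\cU\otimes_F\cV\subset L^n\otimes_FL^n$ is an $n\times n$ array with entries $c_{uv}\in L\otimes_FL$. Such arrays play the role of the stress matrices of \cite{SC}.

Call a set of positions $\cP\subset[n]\times[n]$ a \emph{pattern}. We attach two numbers to it. The first is
\[
\theta(\cP)=\min\big\{\|\Theta\|:\ \Theta\in\CC^{n\times n},\ \Theta_{uv}=1\text{ for all }(u,v)\in\cP\big\},
\]
where $\|\cdot\|$ is the operator norm. It is a two-sided relative of the Lov\'asz number. The second, $t(\cP)$, is the largest number of columns in which two distinct rows both have a position of $\cP$.

\begin{proposition}\label{prop:support}
Let $F$ have characteristic zero. Suppose that a nonzero word $c\in\cU\otimes_F\cV$ vanishes outside the pattern $\cP$. Then
\[
\text{\rm(a)}\quad r\le\theta(\cP),\qquad\qquad\text{\rm(b)}\quad r\le t(\cP)+1 .
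\]
\end{proposition}
\begin{proof}
Write $c=\sum_{s=1}^\rho a^{(s)}\otimes b^{(s)}$ with $a^{(s)}\in\cU$ and $b^{(s)}\in\cV$. The entry $c_{uv}$ is zero exactly when $\sum_sa_u^{(s)}(g)\,b_v^{(s)}(h)=0$ for all $g,h\in\Gamma$. Since $\Gamma$ is countable, the coefficients of all these series generate a countable field of characteristic zero, which embeds in $\CC$. The embedding preserves both the parity checks and the set of nonzero entries of $c$. We may therefore assume that $F=\CC$.

Now take $\rho$ minimal. Let $U$ be the span of the $a^{(s)}$ and $U'$ the span of the $b^{(s)}$. Apply Lemma~\ref{lem:scale} to both, and choose orthonormal bases in all the spaces $U_u$ and $U'_v$. The tensor $c_{uv}\in U_u\otimes U'_v$ becomes a finite complex matrix $C_{uv}$. The block matrix $C=(C_{uv})$ is nonzero, and its blocks vanish outside $\cP$. The column space of $C$ is $U$, and that of $C^*$ is the complex conjugate of $U'$.

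Let $\Pi$ and $\Pi'$ be the orthogonal projections on these two column spaces, so that $C=\Pi C\Pi'$. Let $E_u$ and $E'_v$ be the coordinate projections on the $u$th block of rows and the $v$th block of columns. Then \eqref{eq:flat} says that
\begin{equation}\label{eq:incoh}
\|E_u\Pi\|^2\le1/r,\qquad\|E'_v\Pi'\|^2\le1/r .
\end{equation}

(a) Put $T_u=\Pi E_u\Pi$ and $T'_v=\Pi'E'_v\Pi'$. By \eqref{eq:incoh} we have $0\preceq T_u\preceq I/r$, and also $\sum_uT_u=\Pi$. Every unit vector $y$ therefore satisfies
\[
\sum_u\|T_uy\|^2\le\frac1r\sum_uy^*T_uy\le\frac1r,
\]
and the same holds for the $T'_v$. Let $\Theta$ be equal to $1$ on $\cP$. Then $C=\sum_{u,v}\Theta_{uv}E_uCE'_v$. Multiplying by $\Pi$ on the left and by $\Pi'$ on the right, we get $C=\sum_{u,v}\Theta_{uv}T_uCT'_v$. For unit vectors $y,y'$ it follows that
\[
|y^*Cy'|=\Big|\sum_{u,v}\Theta_{uv}(T_uy)^*(CT'_vy')\Big|
\le\|\Theta\|\Big(\sum_u\|T_uy\|^2\Big)^{\frac12}\Big(\sum_v\|CT'_vy'\|^2\Big)^{\frac12}
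\le\frac{\|\Theta\|\,\|C\|}r .
\]
Taking the maximum over $y,y'$ and dividing by $\|C\|$ gives $r\le\|\Theta\|$.

(b) Write $\|\cdot\|_2$ for the Frobenius norm, and put $t=t(\cP)$ and $\sigma=\|CC^*\|_2^2=\|C^*C\|_2^2$. Since $CC^*=CC^*\Pi$, the bound \eqref{eq:incoh} gives
\begin{equation}\label{eq:diag}
\sum_u\|E_uCC^*E_u\|_2^2\le\frac1r\sum_u\|E_uCC^*\|_2^2=\frac\sigma r .
\end{equation}
In the same way, $\sum_v\|E'_vC^*CE'_v\|_2^2\le\sigma/r$. For $u\ne w$, the $(u,w)$ block of $CC^*$ is $\sum_vC_{uv}C_{wv}^*$, and this sum has at most $t$ nonzero terms. By the Cauchy--Schwarz inequality, the off-diagonal blocks contribute to $\sigma$ at most
\[
t\sum_v\sum_{u,w}\|C_{uv}C_{wv}^*\|_2^2
=t\sum_v\|CE'_vC^*\|_2^2
=t\sum_v\|E'_vC^*CE'_v\|_2^2\le\frac{t\sigma}r .
\]
Adding \eqref{eq:diag}, we obtain $\sigma\le(t+1)\sigma/r$. As $\sigma>0$, this proves (b).
\end{proof}

\section{Storage codes on expanders of rate approaching 1}\label{sec:main}

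We can now prove the completion theorem and derive the codes from it.

\begin{theorem}\label{thm:complete}
Let $F$ be a field of characteristic zero, let $\cP\subset[n]\times[n]$ be a pattern, and let $r$ be a positive integer such that
\[
r>\theta(\cP)\qquad\text{or}\qquad r>t(\cP)+1 .
\]
For any values $w_{uv}\in F$, $(u,v)\in\cP$, there are a division algebra $D$ over $F$ and an $n\times n$ matrix $M$ over $D$ such that $\rk M\le2r$ and $M_{uv}=w_{uv}$ for all $(u,v)\in\cP$.
\end{theorem}

The idea is to look for $M$ in the form $\Phi X^\intercal+X\Psi^\intercal$, where $X=(x_{ui})$ is fixed and the $n\times r$ matrices $\Phi,\Psi$ are unknown. The equations for $\Phi$ and $\Psi$ are linear. Over a commutative field they would be dependent as soon as $|\cP|>2rn$. Here the coefficients act from both sides, and a dependence turns out to be a word of the product code, which Proposition~\ref{prop:support} excludes.

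To make this precise, let $\cF$ be the direct sum of $2rn$ copies of the $L$-bimodule $L\otimes_FL$. Denote the elements $1\otimes1$ of the summands by $\phi_{ui}$ and $\psi_{ui}$, where $u\in[n]$ and $i\in[r]$. Put
\begin{equation}\label{eq:muv}
m_{uv}=\sum_{i=1}^r(\phi_{ui}x_{vi}+x_{ui}\psi_{vi})\in\cF .
\end{equation}
For $e=\sum_sa_s\otimes b_s\in L\otimes_FL$ and an element $m$ of a bimodule on which $F$ acts centrally, write $e\circ m=\sum_sa_smb_s$.

\begin{lemma}\label{lem:indep}
Under the assumptions of Theorem~\ref{thm:complete}, let $c_{uv}\in L\otimes_FL$ satisfy
$\sum_{(u,v)\in\cP}c_{uv}\circ m_{uv}=0$. Then $c_{uv}=0$ for all $(u,v)\in\cP$.
\end{lemma}
\begin{proof}
Set $c_{uv}=0$ outside $\cP$, and view $c$ as an element of $L^n\otimes_FL^n$. Let $\pi,\pi'\colon L^n\to L^r$ be the $F$-linear maps
\[
\pi(a)=\Big(\sum_ua_ux_{ui}\Big)_{i\in[r]},\qquad
\pi'(b)=\Big(\sum_vx_{vi}b_v\Big)_{i\in[r]},
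\]
whose kernels are $\cU$ and $\cV$. By \eqref{eq:muv}, the element $(a\otimes b)\circ m_{uv}$ has component $a\otimes x_{vi}b$ in the summand of $\phi_{ui}$, and component $ax_{ui}\otimes b$ in the summand of $\psi_{vi}$. The assumed relation therefore says that $(\mathrm{id}\otimes\pi')c=0$ and $(\pi\otimes\mathrm{id})c=0$. Hence
\[
c\in(L^n\otimes_F\cV)\cap(\cU\otimes_FL^n)=\cU\otimes_F\cV ,
\]
and Proposition~\ref{prop:support} forces $c=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:complete}]
Add to $\cF$ one more summand $L\otimes_FL$, with generator $\tau$. Let $\cB$ be the quotient of the result by the sub-bimodule generated by the elements
\[
m_{uv}-w_{uv}\tau,\qquad(u,v)\in\cP .
\]
We claim that $\tau\ne0$ in $\cB$. Otherwise $\tau=\sum c_{uv}\circ(m_{uv}-w_{uv}\tau)$ holds in the direct sum for some $c_{uv}$. Projecting on $\cF$ gives $\sum c_{uv}\circ m_{uv}=0$. By Lemma~\ref{lem:indep} all the $c_{uv}$ vanish, so $\tau=0$ in the direct sum, which is false.

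By Theorem~\ref{thm:Cohn}, the tensor ring of $\cB$ over $L$ embeds in a division ring $D$. The field $F$ commutes with $L$ and with $\cB$. Replacing $D$ by the centralizer of $F$, we may assume that $D$ is a division algebra over $F$. The element $\tau$ is invertible in $D$. With $\Phi=(\phi_{ui})$ and $\Psi=(\psi_{ui})$, define
\[
M=\begin{bmatrix}\tau^{-1}\Phi&\tau^{-1}X\end{bmatrix}
\begin{bmatrix}X^\intercal\\ \Psi^\intercal\end{bmatrix}.
\]
This matrix has rank at most $2r$. Its entries are $M_{uv}=\tau^{-1}m_{uv}$, and these equal $w_{uv}$ on $\cP$.
\end{proof}

For a graph $G$, let $\cP_G$ be the pattern formed by the diagonal and the nonadjacent pairs, and write $\theta(G)=\theta(\cP_G)$.

\begin{theorem}\label{thm:storage}
Let $F$ be a field of characteristic zero and let $G$ be a graph on $N$ vertices. Over some division algebra over $F$, the graph $G$ is fitted by a matrix of rank at most $2\lfloor\theta(G)\rfloor+2$. In particular, if $G$ is $d$-regular with $d\ge1$, it has a linear storage code of rate at least
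\[
1-\frac{2\lambda}d-\frac2N .
\]
\end{theorem}
\begin{proof}
Apply Theorem~\ref{thm:complete} to $\cP_G$, with $r=\lfloor\theta(G)\rfloor+1$ and with the values of the identity matrix. Suppose that $G$ is $d$-regular with adjacency matrix $A$, and let $J$ be the all-one matrix. The matrix $\Theta=J-\frac NdA$ equals $1$ on $\cP_G$. It annihilates the all-one vector and acts as $-\frac NdA$ on the orthogonal complement. Hence $\theta(G)\le N\lambda/d$, and the claim follows from Section~\ref{sec:completion}.
\end{proof}

For the random graph $G(N,1/2)$ we take $\Theta=J-2A$, whose norm is $(2+o(1))\sqrt N$ with high probability \cite{FK}. Almost every graph therefore has a linear index code of length at most $(4+o(1))\sqrt N$ over a division algebra. Over commutative fields, the optimal length of a scalar linear code is $\Theta(N/\log N)$ \cite{GRW,ABGMM}.

Combining Theorem~\ref{thm:storage} with Lemma~\ref{lem:LP}, we obtain a limit on converse bounds for ordinary storage codes.

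\begin{corollary}\label{cor:LP}
Strengthen the linear program \eqref{eq:LP} by any finite number of copy steps and common information steps. Its value on a graph $G$ remains at least $N-2\theta(G)-2$. In particular, it is at least $N(1-2\lambda/d)-2$ for every $d$-regular graph, and at least $N-(4+o(1))\sqrt N$ for almost every graph.
\end{corollary}

Since the prescribed values in Theorem~\ref{thm:complete} are arbitrary, we also obtain a statement about rigidity in the sense of Valiant \cite{Val}.

\begin{corollary}\label{cor:rigid}
Let $W$ be any $N\times N$ matrix over a field $F$ of characteristic zero, and let $G$ be a $d$-regular graph on $[N]$ with $d\ge1$. Over some division algebra over $F$, the rank of $W$ can be brought down to at most $2N\lambda/d+2$ by changing only the entries on the edges of $G$.
\end{corollary}

With a Ramanujan graph, $O(\epsilon^{-2})$ changes in each row reduce the rank to at most $\epsilon N+2$. So a proof that some complex matrix is rigid in Valiant's range has to use a property of $\CC$ that division algebras over $\CC$ lack.

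\section{Tensor products of division algebras}\label{sec:tensor}

Over a field, if $M$ fits $G$ and $M'$ fits the complement of $G$, then their entrywise product is the identity, and so $\rk M\cdot\rk M'\ge N$ \cite{Pee}. We shall see that this fails badly when the two matrices are taken over division algebras.

Throughout this section, $G$ is a $d$-regular graph with $N>32$ vertices, girth at least $5$, and $\lambda/d\le1/32$. The graphs of Example~\ref{ex:LPS} qualify when $p>4096$ and $q$ is large. Put $m=2\lfloor N\lambda/d\rfloor+2$, and note that
\begin{equation}\label{eq:8m}
8m\le N/2+16<N .
\end{equation}

Fix a field $F$ of characteristic zero. Consider first the pattern formed by the diagonal and the edges of $G$. Its rows $u$ and $w$ share the columns in $(\cN(u)\cup\{u\})\cap(\cN(w)\cup\{w\})$. This set is $\{u,w\}$ if $u$ and $w$ are adjacent, and has at most one element otherwise. Theorem~\ref{thm:complete} with $r=4$ thus gives a division algebra $D_1$ and a matrix
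\[
M_1=P_1Q_1,\qquad P_1\in D_1^{N\times8},\quad Q_1\in D_1^{8\times N},
\]
with ones on the diagonal and zeros on the edges. Theorem~\ref{thm:storage} gives a division algebra $D_2$ and a matrix
\[
M_2=P_2Q_2,\qquad P_2\in D_2^{N\times m},\quad Q_2\in D_2^{m\times N},
\]
with ones on the diagonal and zeros on the nonedges. We may take $D_i$ to be generated, as a division algebra over $F$, by the entries of $P_i$ and $Q_i$.

Recall that a ring is \emph{stably finite} if $PQ=I$ implies $QP=I$ for square matrices $P,Q$ over it.

\begin{theorem}\label{thm:tensor}
Over every field $F$ of characteristic zero there are finitely generated division algebras $D_1,D_2$ such that $R=D_1\otimes_FD_2$ is not stably finite. Moreover, there is a surjection of right modules $R^k\to R^N$ for some $k<N$.
\end{theorem}
\begin{proof}
Take $k=8m$, which is less than $N$ by \eqref{eq:8m}. Define $P\in R^{N\times k}$ and $Q\in R^{k\times N}$ by
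\[
P_{u,(i,j)}=(P_1)_{ui}\otimes(P_2)_{uj},\qquad
Q_{(i,j),v}=(Q_1)_{iv}\otimes(Q_2)_{jv}.
\]
Then $(PQ)_{uv}=(M_1)_{uv}\otimes(M_2)_{uv}$. This is $1$ if $u=v$. If $u\ne v$, one of the two factors vanishes. So $PQ=I_N$, and $P$ defines the required surjection. Now pad $P$ with zero columns and $Q$ with zero rows to make them $N\times N$. We still have $PQ=I_N$, while $QP$ has a zero row. Since $R\ne0$, we conclude that $QP\ne I_N$.
\end{proof}

The same product, with one factor replaced by an ordinary block matrix, yields a rank inequality. Bounds of this kind are familiar from the theory of design matrices with block entries \cite{DGOS}.

\begin{lemma}\label{lem:ineq}
Let $K$ be a field of characteristic zero, and let $M=(M_{uv})_{u,v\in V}$ be a block matrix with $k\times k$ blocks over $K$. Then
\begin{align}
\sum_v\rk M_{vv}&\le8\rk M+\sum_{u\ne v,\ u\notin\cN(v)}\rk M_{uv},\label{eq:ineq1}\\
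\sum_v\rk M_{vv}&\le m\rk M+\sum_{u\in\cN(v)}\rk M_{uv},\label{eq:ineq2}
\end{align}
where the sums on the right run over ordered pairs $(u,v)$.
\end{lemma}
\begin{proof}
Construct $D_1$ and $M_1=P_1Q_1$ with $F=K$. Consider the following matrix over $D_1$:
\[
H=\sum_{i=1}^8\diag\big((P_1)_{ui}I_k\big)_{u\in V}\;M\;\diag\big((Q_1)_{iv}I_k\big)_{v\in V}.
\]
Clearly $\rk H\le8\rk M$. The entries of $M$ are central in $D_1$, so $H_{uv}=(M_1)_{uv}M_{uv}$. Thus $H$ has the same diagonal blocks as $M$, its blocks on the edges are zero, and $\rk H_{uv}\le\rk M_{uv}$ on the nonedges. Subadditivity of the rank gives \eqref{eq:ineq1}. The same argument with $M_2$ gives \eqref{eq:ineq2}.
\end{proof}

In particular, \eqref{eq:ineq1} bounds by $7/8$ the rate of every $K$-linear storage code on $G$ with alphabet $K^k$, however large $k$ is. The codes of Theorem~\ref{thm:storage} therefore cannot be imitated by block matrices over $K$, even approximately.

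To state this in the usual terms, take positive integers $k_1,k_2,\dots$ and an ultrafilter $\omega$ on the indices. The \emph{rank ultraproduct} over $K$ is the quotient of $\prod_jK^{k_j\times k_j}$ by the ideal of sequences $(A_j)$ with $\lim_\omega\rk A_j/k_j=0$. A division algebra is \emph{linear sofic} over $K$ if it has a unital embedding in such a ring \cite{AP}.

\begin{theorem}\label{thm:sofic}
The division algebras $D_1$ and $D_2$ are not linear sofic over any field $K$ of characteristic zero.
\end{theorem}
\begin{proof}
Suppose that $D_2$ embeds in a rank ultraproduct over $K$. Represent every entry of $P_2$ and $Q_2$ by a sequence of matrices. For each $j$ we obtain block matrices $P^{(j)}$ and $Q^{(j)}$, and their product $M^{(j)}$ has rank at most $mk_j$. Along $\omega$, the ratio $\rk M^{(j)}_{uv}/k_j$ tends to $1$ on the diagonal and to $0$ on the nonedges. Dividing \eqref{eq:ineq1} by $k_j$ and passing to the limit gives $N\le8m$, contrary to \eqref{eq:8m}. For $D_1$, argue in the same way with $P_1$, $Q_1$ and \eqref{eq:ineq2}.
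\end{proof}

\section{Discussion}\label{sec:discussion}

\subsection{The role of the characteristic}
We used characteristic zero only to pass to Hermitian norms, but Theorem~\ref{thm:complete} is false without it. Let $B$ be the incidence matrix of the projective plane over the field with $2^s$ elements, with the lines ordered so that the diagonal of $B$ consists of ones. It has order $n=4^s+2^s+1$ and binary rank $3^s+1$ \cite{Smi}, and its support $\cP$ has $t(\cP)=1$. Suppose that a matrix of rank at most $6$ over a division ring of characteristic $2$ agreed with the identity on $\cP$. Its entrywise product with $B$ would be $I_n$. As in Lemma~\ref{lem:ineq}, this would give $n\le6(3^s+1)$, which fails for large $s$.

\subsection{Open problems}\hspace{1cm}

1. \emph{Finite alphabets:} Does every regular graph with small enough $\lambda/d$ have a storage code of rate close to $1$ over some finite alphabet? By Corollary~\ref{cor:LP}, a negative answer needs a method that goes beyond the copy lemma. A positive answer would follow if the algebras of Theorem~\ref{thm:storage}, taken over $\mathbb Q$, could be approximated by matrices over finite fields of growing characteristic. Theorem~\ref{thm:sofic} does not exclude this.

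2. \emph{The exact redundancy:} For a random $d$-regular graph we obtain redundancy $O(N/\sqrt d)$ over a division algebra, whereas the independence number is of order $N(\log d)/d$. Which of the two is closer to the truth?

3. \emph{Division algebras:} Do Theorems~\ref{thm:tensor} and~\ref{thm:sofic} hold in positive characteristic? Can the surjection in Theorem~\ref{thm:tensor} be made an isomorphism?

\end{document}
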